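# Magnetic bags with an empty interior for the SU(2) Bogomolny equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Bogomolny equation $*F_A=d_A\Phi$ in $\mathbb R^3$ and a smooth, bounded, strictly star-shaped domain $\Omega$. For every large $N$ we find a monopole of charge $N$ which condenses in a wall of thickness $N^{-1/2}$ along $\partial\Omega$. Outside the wall it is abelian up to exponentially small terms and has size $N$. Inside, its fields, without any normalization, are smaller than any prescribed power of $1/N$. They are exponentially small if $\Omega$ is a ball.

## 1. Introduction and statement of the main result

A monopole consists of an $SU(2)$ connection $A$ on $\mathbb R^3$ and a Higgs field $\Phi:\mathbb R^3\to\mathfrak{su}(2)$ such that
$$*F_A=d_A\Phi,\qquad |\Phi|\to m>0\ \text{ as }|x|\to\infty, \tag{1.1}$$
where $|a|^2=-2\operatorname{tr}a^2$. The function $|\Phi|$ is subharmonic, $d_A\Phi$ tends to zero at infinity, and $|\Phi|=m-N/|x|+o(1/|x|)$ for an integer $N$; see [JT]. One calls $m$ the mass and $N$ the charge.

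Bolognesi [B] predicted that monopoles of large charge can form *magnetic bags*. Let $\Omega$ be a smooth bounded domain with boundary $\Sigma$ and outer normal $\nu$. Let $\phi$ be the continuous solution of
$$\phi=0\ \text{ in }\overline\Omega,\qquad \Delta\phi=0\ \text{ outside }\overline\Omega,\qquad \phi=m_0-\frac1{|x|}+O(|x|^{-2}), \tag{1.2}$$
so that $1/m_0$ is the capacity of $\Omega$. In a bag, a thin wall along $\Sigma$ separates an abelian field with $|\Phi|\approx N\phi$ from an empty interior.

This picture contains two different assertions. The first is that $|\Phi|/N\to\phi$ along a sequence of monopoles. It was formulated in [H, HPS] and was recently proved by Sun and Wang [SW], also for nested surfaces. Earlier, Taubes [T] had treated the sphere by gluing $N$ monopoles of charge one. In our units, his solutions satisfy $|\Phi|\le CN^{1/2}(\ln N)^{21}$ in the interior.

The second assertion is that the interior is really empty. Manton [M] argued that if the interior Higgs field is much larger than $N^{1/2}$, then one has a layer of separated unit monopoles and not a bag. A genuine bag should be a curved copy of Ward's doubly periodic wall [W], with thickness $N^{-1/2}$, lattice defects, and almost no field behind it; see also Lee and Weinberg [LW]. The existence of such solutions is recorded as open in [M] and [HPS]. The limit of $\Phi/N$ cannot detect them. To our knowledge, no family of bags with interior Higgs field $o(N^{1/2})$ has been constructed, even for the sphere. This is the problem we solve.

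Our starting point is the construction of boundary layers for the Keller–Segel system by del Pino, Pistoia and Vaira [dPV]. There the width of the layer is a function on the boundary, determined by the Dirichlet-to-Neumann map of an outer problem. Let us see formally what this gives here. From now on $\Omega$ is *strictly star-shaped*: in polar coordinates $x=(r,w)$ we have $\Sigma=\{r=r_0(w)\}$, with $r_0$ smooth and positive. Put
$$\varepsilon=N^{-1/2},\qquad d(x)=\operatorname{dist}(x,\Sigma),\qquad \hat x=x/|x|.$$
The flat wall we use has $|\Phi|\sim4(\hat x\cdot\nu)t$ at a large distance $t$ on its outer side. If we shrink it by a factor $\varepsilon\mu$, its slope becomes $4(\hat x\cdot\nu)/(\varepsilon\mu)^2$. This matches the slope of $N\phi$ when
$$\mu=2\Big(\frac{\hat x\cdot\nu}{\partial_\nu\phi}\Big)^{1/2}\quad\text{on }\Sigma. \tag{1.3}$$

**Theorem 1.1.** *Let $q\ge2$ be an integer. There are $C,c>0$ such that, for every sufficiently large $N$, there is a monopole of charge $N$ and mass $Nm_0$ satisfying*
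$$\big||\Phi|-N\phi\big|\le\frac{C}{\varepsilon+d}\qquad\text{in }\mathbb R^3, \tag{1.4}$$
$$\Phi\ne0\quad\text{and}\quad\Big|d_A\frac{\Phi}{|\Phi|}\Big|\le\frac C\varepsilon e^{-cd/\varepsilon}\qquad\text{outside }\Omega,\text{ where }d\ge C\varepsilon, \tag{1.5}$$
$$\varepsilon|\Phi|+\varepsilon^2|F_A|\le C\,(1+d/\varepsilon)^{-q}\qquad\text{in }\Omega. \tag{1.6}$$
*If $\Omega$ is a ball, the right-hand side of (1.6) can be replaced by $Ce^{-cd/\varepsilon}$.*

At the centre of a spherical bag, Taubes' bound $N^{1/2}(\ln N)^{21}$ is thus replaced by $e^{-c\sqrt N}$. The thickness $\varepsilon$ is optimal (Remark 4.3). The interior may also be filled with any other solution.

**Theorem 1.2.** *Let $(A_*,\Phi_*)$ be a smooth solution of $*F_A=d_A\Phi$ in a neighbourhood of $\overline\Omega$. There are monopoles of charge $N$ and mass $Nm_0$ which satisfy (1.4) and (1.5) and converge, up to gauge, to $(A_*,\Phi_*)$ in $C^\infty_{\rm loc}(\Omega)$ as $N\to\infty$.*

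This is a Runge theorem for monopoles, comparable to Donaldson's for instantons [D1]. We do not treat domains which are not star-shaped, we obtain exponential decay inside only for the ball, and we do not locate the individual zeros of $\Phi$.

Unlike the profile in [dPV], our wall has a lattice structure, and the lattice cannot be closed up on a sphere. The error of our approximation is therefore of order one at the scale of the wall, so a perturbation argument is not available. We work instead in the radial gauge of Jarvis [J], where a monopole is a map into hyperbolic space and a nonlinear maximum principle holds.

Section 2 builds the main term and Section 3 estimates its error. Section 4 studies the remainder and chooses a free function on $\Sigma$ so as to empty the interior. The a priori estimate on which this rests is proved by blow-up in Section 5. The constants $C,c$ never depend on $N$.

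## 2. The main term

### 2.1. The problem in the radial gauge

Regard $w$ as a stereographic coordinate on $S^2$ and set
$$\mathcal L=\partial_r^2+r^{-2}\Delta_{S^2},\qquad \Delta_{S^2}=(1+|w|^2)^2\partial_w\partial_{\bar w}.$$
This operator is symmetric for the measure $dr\,d\omega$. It satisfies $\mathcal Lu=r\Delta(u/r)$ and $\mathcal L1=\mathcal Lr=0$. A *subsolution* is a function with $\mathcal Lu\ge0$. The symbol $\sum'$ denotes a sum over $D=\partial_r,\partial_w$, with respective weights $1$ and $r^{-2}(1+|w|^2)^2$.

Let $\mathfrak p$ be the space of traceless hermitian $2\times2$ matrices, with norm $|u|^2=\frac12\operatorname{tr}u^2$. Then $\mathbb H=\exp\mathfrak p$ is hyperbolic space, with $2\cosh\operatorname{dist}(H,K)=\operatorname{tr}(K^{-1}H)$. The map $\log:\mathbb H\to\mathfrak p$ is $1$-Lipschitz, and $|\log H|=\operatorname{dist}(H,I)$. We write $|s|_H^2=s^*Hs$.

Take a solution of the Bogomolny equation on a star-shaped open set, in radial gauge. Solve $\partial_rG=i\Phi G$ with $G(0)=I$, and call $H=G^*G$ its *metric*. The metric determines $(A,\Phi)$. For a suitable orientation of $S^2$ it satisfies [J, IS]
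$$\mathcal E(H):=\sum{}'\,\bar D(H^{-1}DH)=0,\qquad |\Phi|=|\partial_rH|_{\mathbb H}. \tag{2.1}$$

We use the following theorem of Jarvis [J]. *For every $m>0$ and every rational map $R:S^2\to\mathbb{CP}^1$ of degree $N$, there is a monopole of mass $m$ and charge $N$ such that $G\hat R(w)$ decays along each ray $w$.* Here $\hat R(w)$ is a unit vector in the line $R(w)$.

The metric of this monopole satisfies, uniformly in $w$,
$$\operatorname{dist}(H,I)\le mr,\qquad \log|\hat R|_H^2=-mr+o(r)\quad(r\to\infty). \tag{2.2}$$
The first bound follows from $|\Phi|\le m$. For the second, note that at large $r$ a solution of $\partial_rs=i\Phi s$ making a definite angle with the negative eigenline of $i\Phi$ is driven towards the positive one, and grows.

Let $\pi_R$ be the orthogonal projection onto the line $R$. For $\Psi\in\mathbb R$ put $\mathcal H(R,\Psi)=e^\Psi(1-\pi_R)+e^{-\Psi}\pi_R$. Then
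$$2\cosh\operatorname{dist}\big(H,\mathcal H(R,\Psi)\big)=e^{\Psi}|\hat R|_H^2+e^{-\Psi}|\hat R^\perp|_H^2. \tag{2.3}$$

If $(R,S)$ is a local frame of determinant one, holomorphic in $w$ and independent of $r$, we may write $|aR+bS|_H^2=e^f|a+\kappa b|^2+e^{-f}|b|^2$. The first column of $H^{-1}DH$ is then $(Df-e^{2f}\kappa D\bar\kappa,\ e^{2f}D\bar\kappa)$, so (2.1) gives
$$\mathcal Lf=\sum{}'e^{2f}|\bar D\kappa|^2,\qquad \sum{}'D(e^{2f}\bar D\kappa)=0,\qquad |\Phi|^2=f_r^2+e^{2f}|\kappa_r|^2. \tag{2.4}$$

The next identity is standard in Hermitian–Einstein theory; compare [UY].

**Lemma 2.1.** *Let $\sigma=\operatorname{dist}(H,K)$. Where $\sigma>0$, let $\pi$ be the spectral projection of $K^{-1}H$ for the eigenvalue $e^\sigma$. Put $D_K=D+[K^{-1}DK,\,\cdot\,]$, $a=\pi(D_K\pi)(1-\pi)$ and $b=(1-\pi)(D_K\pi)\pi$. Then*
$$\mathcal L\sigma=\operatorname{tr}\pi\big(\mathcal E(H)-\mathcal E(K)\big)+\sum{}'\Big[(1-e^{-2\sigma})|a|_K^2+(e^{2\sigma}-1)|b|_K^2\Big]. \tag{2.5}$$

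**Proof.** With $h=K^{-1}H$ we have $\mathcal E(H)-\mathcal E(K)=\sum'\bar DY$, where
$$Y=h^{-1}D_Kh=(2\pi-1)D\sigma+(1-e^{-2\sigma})a+(e^{2\sigma}-1)b.$$
Moreover $\operatorname{tr}(\pi\bar DY)=\bar DD\sigma-\operatorname{tr}((\bar D\pi)Y)$, and $\bar D\pi$ is the $K$-adjoint of $a+b$. ∎

If $\mathcal E(H)=0$, it follows that
$$\mathcal L\sigma\ge-|\mathcal E(K)|_K \tag{2.6}$$
in the sense of distributions. For $K=I$ we also get, where $\sigma>0$,
$$\mathcal L\sigma\ge\sinh(2\sigma)|\partial_r\pi|^2+(1-e^{-2\sigma})r^{-2}|\nabla_{S^2}\pi|^2. \tag{2.7}$$

**Lemma 2.2.** *Let $\delta\le M$ and $j\ge0$.*

*(a) If $\mathcal E(H)=0$ and $\operatorname{dist}(H,I)\le\delta$ in $B(x,2\rho)$, with $\rho\le|x|/4$, then $\rho^j|\nabla^j\log H|\le C_{j,M}\,\delta$ in $B(x,\rho)$.*

*(b) If $*F_A=d_A\Phi$ and $\rho|\Phi|\le\delta$ in $B(x,2\rho)$, then $\rho^{2+j}|\nabla_A^jF_A|\le C_{j,M}\,\delta$ in $B(x,\rho)$.*

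**Proof.** Equation (2.1) is the Hermitian–Einstein equation on the product of the hyperbolic half-plane and $S^2$, for metrics independent of the horizontal variable. So (a) is the interior estimate of Bando and Siu [BS]; see [JW, Appendix C].

For (b), take $\rho=1$ and $g=|F_A|$. The identity $\Delta|\Phi|^2=2g^2$ bounds $g$ by $C\delta$ in $L^2_{\rm loc}$. The Bochner formula gives $\Delta g\ge-Cg^2$. Since $2>3/2$, Moser iteration yields $g\le C\delta$. Elliptic regularity gives the derivatives. ∎

### 2.2. The scaled problem close to the boundary

Set $\psi=0$ in $\Omega$ and $\psi(r,w)=\int_{r_0(w)}^r\phi(s,w)\,ds$ outside. There $\partial_r(r^2\mathcal L\psi)=r^2\Delta\phi=0$. On $\Sigma$, both $\psi$ and $\nabla\psi$ vanish, and the exterior Hessian of $\psi$ is $\frac{\partial_\nu\phi}{\hat x\cdot\nu}\,\nu\otimes\nu$. Hence
$$r^2\mathcal L\psi=\rho_0(w):=r_0^2\,\frac{\partial_\nu\phi}{\hat x\cdot\nu}\qquad\text{outside }\Omega. \tag{2.8}$$

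By Hopf's lemma $\rho_0>0$, and $\int\rho_0\,d\omega=\int_\Sigma\partial_\nu\phi=4\pi$. Therefore the line bundle $\mathcal O(1)$ has a hermitian metric whose local weights $\varphi$ satisfy $\Delta_{S^2}\varphi=\rho_0$. A pair $R=(R_1,R_2)$ of holomorphic sections of $\mathcal O(N)$ has pointwise norm $\|R\|^2=|R|^2e^{-N\varphi}$. We call $R$ **$\Lambda$-admissible** if
$$\theta:=\log\|R\|^2\quad\text{satisfies}\quad|\theta|\le\Lambda\ \text{ on }S^2.$$
Such a pair defines a rational map of degree $N$. Cauchy's estimates give $|\nabla^j\theta|\le C\varepsilon^{-j}$, and we put
$$\rho_R:=\Delta_{S^2}\log|R|^2=N\rho_0+\Delta_{S^2}\theta=O(\varepsilon^{-2}).$$

Given $x_0=(r_0(w_0),w_0)\in\Sigma$, choose a holomorphic coordinate $\xi$ and a frame at $w_0$ in which $\varphi=|\xi|^2+O(|\xi|^3)$. The *scaled coordinates* are
$$\zeta=\xi/\varepsilon,\qquad z=\frac{r-r_0(w_0)}{\varepsilon\mu(x_0)},$$
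with $\mu$ as in (1.3). As $N\to\infty$ they become Euclidean coordinates with unit of length $\varepsilon\mu(x_0)$. The surface $\Sigma$ tends to a plane $\{t=0\}$ of bounded slope, where $t$ is the signed distance, positive above the plane. Moreover $(\varepsilon\mu)^2\mathcal L\to\Delta$, $N\varphi\to|\zeta|^2$ and $N\psi\to2t_+^2$. Equation (2.1) tends to
$$\partial_z(H^{-1}\partial_zH)+4\,\partial_{\bar\zeta}(H^{-1}\partial_\zeta H)=0, \tag{2.9}$$
for which (2.4), Lemma 2.1 and Lemma 2.2(a) remain valid.

We denote by $d_N$ the distance on $S^2$ for the metric $\frac N4\rho_0\,g_{S^2}$. This metric tends to $|d\zeta|^2$.

### 2.3. The profile of the wall

The operators $M_pf(\zeta)=e^{\bar p\zeta-|p|^2/2}f(\zeta-p)$ translate $|f|^2e^{-|\zeta|^2}$ by $p$. Let $\alpha=\sqrt{\pi/2}$. Then $M_\alpha$ and $M_{i\alpha}$ anticommute, and so do the Pauli matrices $X$ and $Z$. For $e\in\mathbb C^2$ define
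$$\Theta=\sum_{j,k\in\mathbb Z}i^{jk}\,\big(M_{\alpha(j+ik)}1\big)\,X^jZ^ke.$$
This is the sum of the orbit of the constant $e$ under the commuting operators $XM_\alpha$ and $ZM_{i\alpha}$. Hence
$$M_\alpha\Theta=X\Theta,\qquad M_{i\alpha}\Theta=Z\Theta. \tag{2.10}$$

The linear map $e\mapsto\Theta(0)$ has positive trace, so we can fix $e$ with $\Theta\not\equiv0$. The function $|\Theta|^2e^{-|\zeta|^2}$ is periodic under $\alpha\mathbb Z[i]$. If it vanished somewhere, a nonzero component of $\Theta$ would have zeros of density at least $2/\pi$. This contradicts Jensen's formula, because $|\Theta|\le Ce^{|\zeta|^2/2}$. Thus $|\Theta|^2e^{-|\zeta|^2}$ lies between two positive constants.

**Lemma 2.3.** *Let $\gamma\in\mathfrak p$ with $|\gamma|\le B$, and let $H$ solve (2.9) in $\mathbb R^3$. Assume that $\operatorname{dist}\big(H,\mathcal H(e^{-\gamma/2}\Theta,2t_+^2)\big)\le M$. Then $H$ is doubly periodic, and*
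$$\operatorname{dist}(H,e^\gamma)\le C/|t|\qquad\text{for }t\le-1,$$
*where $C$ depends only on $B$, $M$ and the bound for the slope.*

**Proof.** By (2.3), replacing $H$ by $e^{-\gamma/2}He^{-\gamma/2}$ reduces the statement to the case $\gamma=0$.

*Step 1: there is at most one solution at bounded distance from $\mathcal H(\Theta,2t_+^2)$.* Let $H$ and $K$ be two of them. Then $\sigma=\operatorname{dist}(H,K)$ is bounded and subharmonic. Its supremum over the plane $\{t=\text{const}\}$ is a bounded convex function of $t$, hence a constant $\sigma_0$. Translate by periods of the model and pass to the limit using Lemma 2.2(a). We may then assume that the supremum is attained, so $\sigma\equiv\sigma_0$.

Suppose that $\sigma_0>0$. By (2.5), $a=b=0$. Both eigenlines of $K^{-1}H$ are therefore holomorphic and independent of $z$. Let $s(\zeta)$ be an entire generator of one of them. By (2.4), $f=\log|s|_K^2$ is harmonic in $\mathbb R^3$.

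The harmonic function $f(\zeta,z+1)-f(\zeta,z)$ is bounded by $C(1+t_+)$. It is thus affine and bounded on a half-space, hence constant. The constant is zero, because $f(\zeta,z)$ stays bounded as $z\to-\infty$. So $f$ is periodic in $z$. But the norm of $s(\zeta)$ in the model metric tends to $0$ or to $\infty$ as $z\to+\infty$, a contradiction.

*Step 2: symmetry.* Consider the translations parallel to $\{t=0\}$ which move $\zeta$ by $\alpha$ and by $i\alpha$. By (2.10) they conjugate the model by $X$ and by $Z$. By Step 1 they do the same to $H$, which is therefore doubly periodic.

For $t\le-1$, Lemma 2.2(a) gives $|\nabla u|\le C/|t|$, where $u=\log H$. Hence $|u-XuX|+|u-ZuZ|\le C/|t|$. Since $u+XuX+ZuZ+XZuZX=0$, we conclude that $|u|\le C/|t|$. ∎

### 2.4. How to fit the wall to the boundary

We now construct rational maps which look like $e^{-\gamma/2}\Theta$ on most of the sphere, where $\gamma:S^2\to\mathfrak p$ is a free function. Write $\ell(\gamma)$ for its Lipschitz constant with respect to $d_N$.

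**Lemma 2.4.** *Given $B$, there are $\Lambda,\ell_0,C>0$ with the following property. For every large $P$ and every $N\ge N(P)$, there are a set $\mathcal S\subset S^2$ and a map $\gamma\mapsto R_\gamma$, defined for $|\gamma|\le B$ and $\ell(\gamma)\le\ell_0$ and continuous in the uniform norm, such that:*

*(i) $R_\gamma$ is $\Lambda$-admissible.*

*(ii) For $T\ge1$, the $T$-neighbourhood of $\mathcal S$ fills at most a fraction $CT/P$ of any $d_N$-ball of radius $P$.*

*(iii) Suppose that $P_n\to\infty$, $N_n\ge N(P_n)$, $\ell(\gamma_n)\to0$, $d_{N_n}(w_n,\mathcal S)\to\infty$ and $\gamma_n(w_n)\to\gamma$. Then, along a subsequence and in suitable scaled coordinates at $w_n$, $R_{\gamma_n}$ converges locally uniformly to $e^{-\gamma/2}M_p\Theta$ for some $p\in\mathbb C$.*

**Proof.** We use sums of peak sections, as in Donaldson [D2], with the Lovász local lemma in place of his iteration.

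For $p\in S^2$ let $s_p$ be the Bergman kernel of $\mathcal O(N)$ based at $p$, normalized by $\|s_p(p)\|=1$. It satisfies $\|s_p\|\le Ce^{-cd_N(\cdot,p)}$. In scaled coordinates centred at bounded $d_N$-distance from $p$, it equals $M_{\zeta(p)}1+o(1)$ up to a phase; see [MM1, MM2]. We choose $N(P)\ge P$ so large that all the errors $o(1)$ below are smaller than $1/P$.

Take a maximal $P$-separated set in $(S^2,d_N)$, and let $\mathcal S$ be the union of the boundaries of its Voronoi cells. Each cell is almost a Euclidean polygon of size comparable to $P$, with a bounded number of sides. This gives (ii).

In each cell use scaled coordinates at its centre. Keep the terms in the series for $\Theta$ whose lattice point lies in the cell, and replace each $M_{\zeta(p)}1$ by $s_p$, with the corresponding phase. Let $R^0$ be the sum over all cells. Then $\|R^0\|\le C$, and in each cell
$$\|R^0-\Theta\|\le Ce^{-cd_N(\cdot,\mathcal S)}+o(1).$$
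Hence $\|R^0\|\ge c_0$ outside the $T_0$-neighbourhood of $\mathcal S$, with $c_0$ and $T_0$ independent of $P$.

Let $\mathcal Z$ be a maximal $1$-separated subset of that neighbourhood. Put
$$R=R^0+\sum_{p\in\mathcal Z}c_ps_p,$$
where the $c_p\in\mathbb C^2$ are independent and uniformly distributed in a fixed ball. The ball is so small that $\|R-R^0\|\le c_0/2$.

For a large number $L$ put $\eta=L^{-2}$. Let $R^{(p)}$ be obtained by keeping only the random terms within distance $L$ of $p$. Let $E_p$ be the event that $\|R^{(p)}\|<2\eta$ somewhere in $B(p,1)$. The function $R^{(p)}/s_p-c_p$ is independent of $c_p$ and is $C$-Lipschitz in $B(p,1)$. So $E_p$ confines $c_p$ to $C\eta^{-2}$ balls of radius $C\eta$ in $\mathbb R^4$, and it has probability at most $CL^{-4}$.

Each $E_p$ is independent of the family of all but $CL^2$ of the other events. For a fixed large $L$, the local lemma [EL] gives a choice of the $c_p$ for which no $E_p$ occurs. The discarded terms contribute at most $Ce^{-cL/2}\le\eta$. Thus $c\le\|R\|\le C$ on $S^2$.

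Finally, write the whole of $R$ as $\sum c_ps_p$ and set
$$R_\gamma=\sum e^{-\gamma(p)/2}c_ps_p.$$
Then $\|R_\gamma-e^{-\gamma/2}R\|\le C\ell(\gamma)$, which gives (i) and (iii). ∎

### 2.5. The main term in the whole space

Fix a smooth function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For an admissible $R$, the main term is
$$H_0=\mathcal H(R,\Psi),\qquad \Psi=\chi(N\psi)\,(N\psi+\theta). \tag{2.11}$$
Note that $H_0=I$ in $\Omega$ and $|\Psi-N\psi|\le C$. From now on $H$ is the metric of the Jarvis monopole with rational map $R$ and mass $Nm_0$. The following estimate is proved in Section 5.

**Proposition 2.5.** *For every $\Lambda$ there are $C$ and $N_0$ such that, if $N\ge N_0$ and $R$ is $\Lambda$-admissible, then $\operatorname{dist}(H,H_0)\le C$ in $\mathbb R^3$.*

## 3. The error estimate

Throughout this section $R$ is $\Lambda$-admissible and $N$ is large.

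**Lemma 3.1.** *We have $\mathcal E(H_0)=0$ in $\Omega$, and $|\mathcal E(H_0)|_{H_0}\le C\varepsilon^{-2}e^{-(r-r_0)/\varepsilon}$ outside $\Omega$.*

**Proof.** Put $\pi=1-\pi_R$ and $a=\partial_w\pi$. Since $R$ is holomorphic,
$$a=\pi a(1-\pi),\qquad \partial_{\bar w}a=-|a|^2(2\pi-1),\qquad (1+|w|^2)^2|a|^2=\rho_R.$$
The formula for $Y$ in Lemma 2.1, with $K=I$, gives
$$\mathcal E(H_0)=\Big[\mathcal L\Psi-\frac{\rho_R}{r^2}(1-e^{-2\Psi})\Big](2\pi-1)+\frac{2(1+|w|^2)^2}{r^2}\Big[\Psi_w\,a^*+e^{-2\Psi}\Psi_{\bar w}\,a\Big].$$
In the metric $H_0$, the norms of $a$ and $a^*$ are $e^{\Psi}|a|$ and $e^{-\Psi}|a|$.

The region $0<N\psi\le2$ has thickness $O(\varepsilon)$, and there every term is $O(\varepsilon^{-2})$. Where $N\psi\ge2$, the matching condition (2.8) gives exactly $\mathcal L\Psi=r^{-2}\rho_R$. With $s=r-r_0$ we have $\psi\ge c\min(s^2,s)$ and $|\nabla_{S^2}\psi|\le Cs$. So the error in this region is at most
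$$C\varepsilon^{-2}(1+s/\varepsilon)\,e^{-cN\min(s^2,s)}\le C\varepsilon^{-2}e^{-s/\varepsilon}.\qquad∎$$

**Lemma 3.2.** *The function $\sigma=\operatorname{dist}(H,H_0)$ satisfies $\sup_{\mathbb R^3}\sigma\le\max_\Sigma\sigma+C$.*

**Proof.** In $\Omega$, $\sigma$ is a subsolution which vanishes at the origin, so $\sigma\le\max_\Sigma\sigma$ there. Outside $\Omega$, the function $\sigma+C_1e^{-(r-r_0)/\varepsilon}$ is a subsolution for a large $C_1$, by (2.6) and Lemma 3.1. Since $\Psi=Nm_0r+o(r)$, formulas (2.2) and (2.3) show that $\sigma=o(r)$. We subtract $\delta r$, apply the maximum principle, and let $\delta\to0$. ∎

## 4. The remainder term

### 4.1. The remainder outside the wall

**Proposition 4.1.** *If $R$ is $\Lambda$-admissible and $N$ is large, then (1.4) and (1.5) hold, with constants depending only on $\Lambda$ and $\Omega$.*

**Proof.** We first record a consequence of Lemma 2.2, in which the subharmonicity of $|\Phi|$ is used near the origin. For small $\rho$ and bounded $\delta$,
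$$\operatorname{dist}(H,I)\le\delta\ \text{ in }\Omega\cap\{d\ge\rho\}\ \Longrightarrow\ \rho|\Phi|+\rho^2|F_A|\le C\delta\ \text{ in }\Omega\cap\{d\ge4\rho\}. \tag{4.1}$$
With Proposition 2.5 this gives $|\Phi|\le C/d$ in $\Omega$. For any fixed $K$, Lemma 2.2(a) likewise gives $|\Phi|\le C/\varepsilon$ where $d\le K\varepsilon$.

It remains to consider a point $x\notin\Omega$ with $d(x)\ge K\varepsilon$, where $K$ is large. Put $\rho=\min(d(x)/2,|x|/4)$ and $V=N\phi(x)$. In $B(x,\rho)$, $N\phi$ is comparable to $V$ and $N\psi\ge cV\rho$. Moreover $V\ge c/\varepsilon$ and $V\rho\ge cKd(x)/\varepsilon$.

Complete $R$ to a holomorphic frame over this ball. Let $(f,\kappa)$ and $(f_0,\kappa_0)$ be the coordinates of $H$ and $H_0$ used in (2.4). Then $f_0=N\varphi-N\psi$, so $\mathcal Lf_0=0$ and $\partial_rf_0=-N\phi$. The function $\kappa_0$ does not depend on $r$. By Proposition 2.5, both $u=f-f_0$ and $y=e^{f_0}(\kappa-\kappa_0)$ are bounded.

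Let $\beta$ have components $e^f\bar D\kappa$, and $\beta_0$ components $e^{f_0}\bar D\kappa_0$, measured with the weights of $\sum'$. Then
$$|\beta_0|=e^{-\Psi}\sqrt{\rho_R}/r\le CVe^{-cV\rho}.$$

Let $\eta$ be Lipschitz and supported in $\overline{B(x,\rho)}$. Test the second equation in (2.4) with $\eta^2(\bar\kappa-\bar\kappa_0)$. This gives
$$\|\eta\beta\|_2\le C\|\eta\beta_0\|_2+C\|y\nabla\eta\|_2.$$
Integration by parts in $r$, using $-\partial_rf_0\ge cV$, gives
$$V\|\eta y\|_2\le C\big\|e^{f_0}\partial_r\big(\eta(\kappa-\kappa_0)\big)\big\|_2\le C\|\eta\beta\|_2+C\|y\nabla\eta\|_2.$$
Choose $\eta=(e^{\delta V(\rho-|\cdot-x|)}-1)_+$ with $\delta$ small and fixed. Since $|\nabla\eta|\le\delta V(\eta+1)$, we can absorb the terms containing $\eta y$. We obtain
$$\int_{B(x,\rho/2)}|\beta|^2\le CV^2\rho^3e^{-\delta V\rho}.$$

On any ball of radius $1/V$ in this region, a holomorphic change of frame makes $f_0$ and $\kappa_0$ bounded. Indeed, $|\partial_rf_0|\le CV$, the Hessian of $f_0$ is $O(V^2)$, and $|\beta_0|\le CV$. In that frame $H$ is bounded, so Lemma 2.2(a) gives $|\nabla^j\beta|\le CV^{1+j}$. By interpolation,
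$$|\beta|+V^{-1}|\nabla\beta|\le CVe^{-cV\rho}\qquad\text{in }B(x,\rho/4).$$

Since $u$ is bounded and $\mathcal Lu=|\beta|^2$, it follows that $|\nabla u(x)|\le C/\rho$. The last identity in (2.4) now gives (1.4). In a unitary frame adapted to the line $R$, the off-diagonal entries of $A$ and $\Phi$ are $O(|\beta|)$, while the diagonal part of $\Phi$ has length $|f_r|\ge V/2$. This gives (1.5). ∎

### 4.2. The remainder just behind the wall

Let $H^\gamma$ be the metric associated with $R_\gamma$. For fixed $N$, it depends continuously on $\gamma$, locally uniformly in $x\neq0$. Indeed, if $\gamma_i\to\gamma$, then Proposition 2.5 and Lemma 2.2(a) make the sequence $H^{\gamma_i}$ compact. The distance from any limit to $H^\gamma$ is a bounded subsolution which vanishes at the origin, by (2.2). Comparison with $\delta r$ shows that it is zero.

**Proposition 4.2.** *Given $B$ and $\eta>0$, there are $P$ and $\ell_1\in(0,\ell_0]$ such that, for all large $N$ and all $\gamma$ with $|\gamma|\le B$ and $\ell(\gamma)\le\ell_1$,*
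$$\operatorname{dist}\big(H^\gamma(r,w),e^{\gamma(w)}\big)\le\eta\qquad\text{on }\Sigma_0:=(1-2P\varepsilon)\Sigma.$$

**Proof.** *Step 1: away from the defects.* We claim that there is $C_1$ with the following property. For every large $T_1$ there are $T_2\ge T_1$ and $\ell_2>0$ such that
$$\operatorname{dist}(H^\gamma,e^\gamma)\le C_1/T_1\qquad\text{on }(1-T_1\varepsilon)\Sigma\cap\{d_N(w,\mathcal S)\ge T_2\},$$
whenever $P\ge T_2$, $N\ge N(P)$ and $\ell(\gamma)\le\ell_2$.

If not, we obtain a sequence as in Lemma 2.4(iii). By Proposition 2.5 and Lemma 2.2(a), the metrics converge in scaled coordinates to a solution of (2.9). After a translation, this solution satisfies the hypothesis of Lemma 2.3, with $M$ depending only on $B$ and $\Omega$. The points in question converge to a point with $t\le-cT_1$. This is a contradiction if $C_1$ is large.

*Step 2: averaging over the defects.* Fix $x=(r,w)\in\Sigma_0$ and put $\sigma=\operatorname{dist}(H^\gamma,e^{\gamma(w)})$, where the second metric is constant. The function $\sigma/r$ is bounded and subharmonic between $\frac12\Sigma$ and $(1-T_1\varepsilon)\Sigma$. The Poisson kernel of this region at $x$ is at most
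$$CP\varepsilon\,(P\varepsilon+|x-x'|)^{-3}.$$
On the outer boundary, and off the $T_2$-neighbourhood of $\mathcal S$, we have $\sigma(x')\le C_1/T_1+C(\ell(\gamma)|x-x'|/\varepsilon)^{1/2}$. By Lemma 2.4(ii),
$$\sigma(x)\le C\Big(\frac1{T_1}+\sqrt{P\ell(\gamma)}+\frac{T_2}P+P\varepsilon\Big).$$
We choose $T_1$, $P$, $\ell_1$ and $N$, in this order. ∎

### 4.3. Proof of Theorem 1.1 completed

We take $B=1$ and a small $\eta$, to be fixed below. It remains to choose $\gamma$. Let $k=c\ell_1/\varepsilon$, with $c$ so small that a Lipschitz constant $k$ for the round metric implies $\ell(\gamma)\le\ell_1$. All norms in this subsection are uniform norms, and $C$ is independent of $k$ and $\eta$.

*Step 1: a discrete equation.* Put $\Sigma_n=e^{-n/k}\Sigma_0$. Let $u_n\in C(S^2;\mathfrak p)$ be the restriction of $u=\log H^\gamma$ to $\Sigma_n$.

For $f\in C(S^2;\mathfrak p)$, let $\hat f$ solve $\mathcal L\hat f=0$ inside $\Sigma_0$, with $\hat f=f$ on $\Sigma_0$ and $\hat f(0)=0$. Thus $\hat f/r$ is harmonic. Let $Ef$ be the restriction of $\hat f$ to $\Sigma_1$. Dilations preserve the equation, so $E^nf$ is the restriction of $\hat f$ to $\Sigma_n$. The maximum principle, strict star-shapedness and interior estimates for harmonic functions give
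$$\|E\|\le1,\qquad \operatorname{Lip}(Ef)\le Ck\|f\|,\qquad \|(1-E)^iE^n\|\le C_i(1+n)^{-i}. \tag{4.2}$$

Define $e_n=u_{n+1}-Eu_n$. Inside $\Sigma_n$ we have $|u|\le\|u_n\|$, by (2.6). If this is small, then (2.1) gives $|\mathcal Lu|\le C_2|\nabla u|^2$, and therefore $\mathcal L|u|^2\ge|\nabla u|^2$. So $\langle u,v\rangle+C_2|u|^2$ is a subsolution for every unit $v\in\mathfrak p$. It follows that
$$\|e_n\|\le C_2\|u_n\|^2\qquad\text{whenever }\|u_n\|\text{ is small}. \tag{4.3}$$

*Step 2: approximate inverses of $E^j$.* We construct operators $\mathcal P_j$, $j\ge0$, and numbers $b_j\ge1\ge\omega_n$ such that
$$\|\mathcal P_jf\|+\frac{\operatorname{Lip}(\mathcal P_jf)}k\le Cb_j\|f\|,\qquad \|E^n\mathcal P_j-\mathbf 1_{n\ge j}E^{n-j}\|\le Cb_j\omega_n,\qquad \sum_jb_{j+1}\omega_j^2<\infty. \tag{4.4}$$

For a general $\Omega$, take $\omega_n=(1+n)^{-q}$, $b_j=(1+j)^q$ and
$$\mathcal P_j=E\sum_{i<q}\binom{j+i}i(1-E)^i.$$
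The first bound follows from (4.2), and so does the second when $n\le2j+1$. When $n\ge2j+2$, we combine (4.2) with the polynomial identity
$$1-E^j\mathcal P_j=(1-E)^q\sum_{i\le j}\binom{q-1+i}iE^i,$$
whose coefficients add up to $\binom{q+j}q\le Cb_j$. The series in (4.4) converges because $q\ge2$.

Now let $\Omega$ be a ball, which we centre at the origin. On spherical harmonics of degree $l$, $E$ multiplies by $e^{-s}$, where $s=(l+1)/k$. Take a smooth $\chi_1$ equal to $1$ on $[0,1]$ and to $0$ on $[5/4,\infty)$. Let $\mathcal P_j$ be the multiplier $\chi_1(s)e^{js}$.

The Cesàro means of order two on $S^2$ are positive operators [DX, Chapter 2]. Three summations by parts then show that a rapidly decreasing multiplier $\mathsf m(s)$ has norm at most $3\int s^2|\mathsf m'''|\,ds$ on $C(S^2)$. Hence
$$\|E^n(1-\mathcal P_0)\|\le Ce^{-0.9n},\qquad \|\mathcal P_j\|\le Ce^{1.3j}.$$
Since $\mathcal P_j=E\mathcal P_{j+1}$, (4.4) holds with $\omega_n=e^{-0.9n}$ and $b_j=e^{1.3j}$.

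*Step 3: the choice of $\gamma$.* Let $M$ be a constant to be chosen. Let $\tilde e_j$ be the radial retraction of $e_j$ onto the ball of radius $C_2(M\eta\omega_j)^2$ in $C(S^2;\mathfrak p)$. Consider the compact convex set $\mathcal K=\{\|\gamma\|\le1,\ \operatorname{Lip}\gamma\le k\}$ and the continuous map
$$\mathcal F(\gamma)=-\mathcal P_0(u_0-\gamma)-\sum_{j\ge0}\mathcal P_{j+1}\tilde e_j.$$
Proposition 4.2 gives $\|u_0-\gamma\|\le\eta$. By (4.4), $\mathcal F$ maps $\mathcal K$ into itself as soon as $C(\eta+M^2\eta^2)\le1$. Schauder's theorem provides a fixed point $\gamma$.

We claim that, for this $\gamma$,
$$\|u_n\|\le M\eta\,\omega_n\qquad\text{for all }n\ge0. \tag{4.5}$$
Suppose that this holds for all indices $j<n$. By (4.3), $\tilde e_j=e_j$ for those $j$. Insert $u_0=\mathcal F(\gamma)+(u_0-\gamma)$ in $u_n=E^nu_0+\sum_{j<n}E^{n-1-j}e_j$. We get
$$u_n=(E^n-E^n\mathcal P_0)(u_0-\gamma)+\sum_{j\ge0}\big(\mathbf 1_{n\ge j+1}E^{n-j-1}-E^n\mathcal P_{j+1}\big)\tilde e_j.$$
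By (4.4), $\|u_n\|\le C_3(\eta+M^2\eta^2)\omega_n$. Choosing $M=2C_3$ and then $\eta$ small closes the induction.

Every point of $\Omega$ outside $\Sigma_n$ has $d\le C(P\varepsilon+n/k)$, and $k$ is a fixed multiple of $1/\varepsilon$. So (4.5) and (4.1) give (1.6), and its exponential version for the ball, wherever $d/\varepsilon$ exceeds a fixed constant. In the remaining layer these bounds follow from (1.4) and Lemma 2.2(b). Together with Proposition 4.1, this proves the theorem. ∎

### 4.4. Proof of Theorem 1.2

Let $H_*$ be the metric of $(A_*,\Phi_*)$ and take $\gamma=\log H_*|_\Sigma$. Then $\ell(\gamma)=O(\varepsilon)$. Apply Proposition 4.2 with $\eta=\eta_N\to0$ so slowly that it applies at each large $N$ and $P\varepsilon\to0$. The subsolution $\operatorname{dist}(H^\gamma,H_*)$ tends to zero on $\Sigma_0$, and hence uniformly inside $\Sigma_0$.

By (4.1) and Lemma 2.2(b), the monopoles in radial gauge are bounded in $C^\infty_{\rm loc}(\Omega)$. Every limit has metric $H_*$ and therefore equals $(A_*,\Phi_*)$. Since $\Lambda$ does not depend on $P$, Proposition 4.1 applies with uniform constants. ∎

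**Remark 4.3.** No sequence of monopoles satisfies $\sup\big||\Phi|-N\phi\big|=o(1/\varepsilon)$. Otherwise, in scaled coordinates, the rescaled $|\Phi|^2$ would converge to a positive multiple of $t_+^2$. By Lemma 2.2(b) it would also be locally bounded in $C^3$, which is impossible. In this sense the wall cannot be thinner.

## 5. The a priori estimate

In this section we prove Proposition 2.5. The idea of extracting a limiting line from a diverging sequence of metrics comes from Uhlenbeck and Yau [UY].

Suppose that there are $\Lambda$-admissible maps $R_n$, of degrees $N_n\to\infty$, such that $\sigma_n=\operatorname{dist}(H_n,H_{0,n})$ has supremum $m_n\to\infty$. By Lemma 3.2, $m_n$ is finite and there are $x_n\in\Sigma$ with $\sigma_n(x_n)\ge m_n-C$.

We use scaled coordinates at $x_n$. We write $B_T$ for the ball of radius $T$ in these coordinates, and $\mathcal L_n\to\Delta$ for the scaled operator, which is symmetric for the scaled measure $dr\,d\omega$. Along a subsequence, locally uniformly,
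$$R_n\to R,\quad e^{-\Lambda}\le|R|^2e^{-|\zeta|^2}\le e^\Lambda,\qquad \Psi_n\to\Psi=2t_+^2+O(1).$$
In what follows we always let $n\to\infty$ with $T\ge1$ fixed. The constants are independent of $T$.

*Step 1: $\sigma_n$ stays close to its supremum.* The function $\tau_n=m_n-\sigma_n$ is nonnegative, and $\tau_n(x_n)\le C$. By (2.6) and Lemma 3.1, $\mathcal L_n\tau_n$ is bounded above by a function which is bounded and decays exponentially with the scaled distance from $\Sigma$. The Newtonian potential of that function over $B_T$, at the centre, is $O(T)$. The mean value inequality for $\tau_n/r$ gives $\int_{B_T}\tau_n\le CT^4$.

Let $\eta_T=\eta(\cdot/T)$, where $\eta$ is a fixed test function. It follows that
$$\limsup_n\Big|\int\sigma_n\,\mathcal L_n\eta_T\Big|=\limsup_n\Big|\int\tau_n\,\mathcal L_n\eta_T\Big|\le C_\eta T^2. \tag{5.1}$$

*Step 2: the limiting line.* Put $\delta_n=\operatorname{dist}(H_n,I)$, and let $\pi_n$ be the projection onto the large eigenline of $H_n$. Since $|\delta_n-\sigma_n|\le|\Psi_n|$, the sequence $m_n-\delta_n$ is bounded in $L^1_{\rm loc}$. Since $\delta_n$ is a subsolution, the measures $\mathcal L_n\delta_n$ are locally bounded, and $\nabla\delta_n$ is bounded in $L^{5/4}_{\rm loc}$.

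Let $\chi_n=\chi(\delta_n-m_n/2)$. Then $\chi_n\to1$ locally in measure, and $\nabla\chi_n\to0$ in $L^1_{\rm loc}$. By (2.7), $\chi_n\nabla\pi_n$ is bounded in $L^2_{\rm loc}$, and $\chi_n\partial_z\pi_n\to0$ in $L^2_{\rm loc}$. Thus a subsequence of $\chi_n\pi_n$ converges almost everywhere to a field $\pi\in H^1_{\rm loc}$ of rank-one projections. This field does not depend on $z$.

Inside $\Omega$ we have $\delta_n=\sigma_n$. Take $\eta\ge0$ supported in $\{t<0\}$ and equal to $1$ on a set $\{|\zeta|\le1\}\times J$, where $J$ is a unit interval. By (2.7) and (5.1), $\int\eta_T|\nabla\pi|^2\le CT^2$. Since $\pi$ is independent of $z$, this gives
$$\int_{|\zeta|\le T}|\nabla\pi|^2\le CT. \tag{5.2}$$

*Step 3: $\pi$ cannot follow $R$.* Put $\vartheta=\operatorname{tr}(\pi_R\pi)\in[0,1]$. We claim that for every $\delta>0$ there is $\delta'>0$ such that, on any unit square $Q\subset\mathbb C$,
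$$\int_Q|\nabla\pi|^2\le\delta'\quad\Longrightarrow\quad|Q\cap\{\vartheta\le\delta'\}|\le\delta.$$

If not, translate a sequence of squares to the origin. The translates of $\pi$ converge in $L^2$ to a constant projection $\pi_\infty$. The corresponding translates $M_pR$ converge to an entire $R_\infty$ with the same two-sided bound as $R$. Moreover $\pi_\infty R_\infty=0$ on a set of positive measure, hence everywhere. So $R_\infty$ is a constant vector times an entire function $h$ without zeros. Then $\log|h|^2-|\zeta|^2$ is bounded, which is impossible because $\log|h|^2$ is harmonic. This proves the claim.

By (5.2), only $O(T/\delta')$ squares of the unit grid in $\{|\zeta|\le T\}$ have energy larger than $\delta'$. Consequently
$$T^{-2}\log\vartheta(T\,\cdot)\to0\quad\text{locally in measure, as }T\to\infty. \tag{5.3}$$

*Step 4: conclusion.* We have $2\cosh\sigma_n=\operatorname{tr}(H_{0,n}^{-1}H_n)$ and $H_n=e^{\delta_n}\pi_n+e^{-\delta_n}(1-\pi_n)$. Therefore, locally boundedly and in measure,
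$$\sigma_n-\delta_n\to\Gamma:=\log\big(e^\Psi\vartheta+e^{-\Psi}(1-\vartheta)\big).$$

Take a nonzero test function $\eta\ge0$ supported in $\{t>0\}$. Since $\delta_n$ is a subsolution, (5.1) gives
$$\int\Gamma\,\Delta\eta_T\le CT^2.$$
On the other hand, $|\Gamma|\le|\Psi|$ and $\Gamma\ge\Psi+\log\vartheta$. By (5.3), $T^{-2}\Gamma(T\,\cdot)$ converges to $2t_+^2$, locally boundedly and in measure. Hence
$$T^{-3}\int\Gamma\,\Delta\eta_T\to\int2t_+^2\,\Delta\eta=4\int\eta>0.$$
The last two displays contradict each other for large $T$, and Proposition 2.5 follows. ∎
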